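\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\S}{\mathcal{S}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\tr}{\mathop{\rm Tr}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\eq}[1]{(\ref{#1})}
\newcommand{\qed}{\hfill$\square$}
\begin{document}
\title{Local Regeneration and the Circuit Complexity\\[5pt]
of Gapped Ground States in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We prove that the unique gapped ground state of any nearest-neighbor
Hamiltonian on an $L\times L$ square can be prepared by a quantum circuit of
quasi-polynomial size. This follows from a strong form of clustering: if the
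spins in a rectangle are lost, such a circuit can restore them while acting
only on a collar of polylogarithmic width.
\end{abstract}

\section{Introduction}\label{sec:intro}

It is widely believed that a ground state below a spectral gap is a simple
state, one that can be built with a modest number of elementary operations.
The basic evidence is the exponential clustering theorem
\cite{hastings2004,ns2006,hk2006}, which derives the decay of correlations
from a gap and a Lieb-Robinson bound \cite{lr1972}. For spin chains the belief
is a theorem. Hastings' area law gives a matrix product approximation with
polynomial bond dimension \cite{hastings2007}, and such a state is generated
by a circuit of polynomial size \cite{schoen2005}. In this paper we prove the
corresponding statement in two dimensions, with quasi-polynomial in place of
polynomial. We assume neither frustration-freeness, nor translation
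invariance, nor a gap for subsystems, nor a gapped path to a solvable model.

In two dimensions, efficient preparation has been known under additional
hypotheses, such as a well-conditioned tensor network with gapped parent
Hamiltonians \cite{stv2012}, a renormalization structure \cite{sm2016}, or an
approximate Markov property \cite{bk2019}. Very recently, OpenAI derived from
the gap alone the two-dimensional area law \cite{openai1} and an approximation
by projected entangled pair states (PEPS) with polynomial bond dimension
\cite{openai2}. Neither result provides a small circuit. An area law need not
lead to an efficient description \cite{ge2016}, and the ability to create
arbitrary PEPS is as strong as postselected quantum computation
\cite{swvc2007}. Grouping the columns of the PEPS gives circuits of size
$e^{O(L\log L)}$, and we know of no better general bound.

Our starting point is one estimate from \cite{openai2}, a polylogarithmic
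bound on a conditional mutual information. In the presence of topological
order this quantity is not small, so local recovery maps cannot simply be
iterated. They do succeed, however, with an amplitude that is much larger than
the errors in a Lieb-Robinson estimate. We show that this amplitude can be
amplified by a local circuit, and we use this to fill a rectangle recursively,
by inserting a strip across its middle. The main difficulty is to produce the
strip. Its state may obey long-range constraints that the nearby terms of the
Hamiltonian do not enforce. We prove that all the ways in which a strip can be
influenced through its ends span a space of small dimension, and we build
these spaces by a second recursion.

Several of the tools are borrowed. The localized Gaussian filter goes back to
\cite{hastings2007,hmns2009}, and \cite{openai1,openai2} use localized filters
to turn a bounded mutual information into a small one. Merging small subspaces
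along a tree is in the spirit of \cite{alvv2017}, and nested amplitude
amplification was used for matrix product unitaries in \cite{stc2025}.

\section{Main Results}\label{sec:main}

Let $\Lambda=\{1,\dots,L\}^2$, $L\geq 2$, with a spin of dimension $q\geq2$ at
each site. For $X\subset\mathbb{Z}^2$ we write $\H_X$ for the Hilbert space of
the spins in $X\cap\Lambda$, and $\H=\H_\Lambda$. Distances are measured in
the maximum norm. The Hamiltonian $H$ is a sum of self-adjoint terms of norm
at most $1$, one for each site and one for each nearest-neighbor edge, plus a
constant. We assume that there are a unit vector $\Omega$ and a $\gamma>0$
such that
\be\label{gap}
H\Omega=0,\qquad H\geq\gamma(1-P),\qquad P=|\Omega\rangle\langle\Omega| .
\ee
The reduced density matrix of $\Omega$ on $X$ is denoted by $\rho_X$.
Constants, including those implicit in $O(\cdot)$, depend only on $q$ and
$\gamma$.

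A circuit is a product of unitary gates, each acting on two spins. It may use
ancillary spins, initially in the state $|0\rangle$, and some spins may be
discarded at the end. Its size is the number of gates. Requiring the gates to
act on neighboring spins would change the size only polynomially.

\begin{theorem}[Local Regeneration]\label{thm:regen}
There is a constant $C$ with the following property. Let $n\geq C\log^7L$ be
an integer, $X\subset\Lambda$ a rectangle, and $Y$ the set of sites at
distance greater than $n^8$ from $X$. Then there is a circuit of size at most
$\exp(Cn^{15})$, acting only on ancillas and on the collar
$\Lambda\setminus(X\cup Y)$, which implements a channel $\mathcal{R}$ with
\be\label{recover}
\Vert\mathcal{R}(\rho_{\Lambda\setminus X})-P\Vert_1\leq e^{-n}.
\ee
Moreover,
\be\label{cluster}
\Vert\rho_{X\cup Y}-\rho_X\otimes\rho_Y\Vert_1\leq e^{-n}.
\ee
\end{theorem}

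The exponential clustering theorem tests the difference in \eq{cluster} only
against products of an observable in $X$ and an observable in $Y$. The bound
\eq{cluster} covers all observables in $X\cup Y$, and by Fannes' inequality it
shows that the mutual information of $X$ and $Y$ is at most $e^{-n/2}$. Bounds
of this kind have been expected to hold in all gapped phases \cite{yi2025}.
They are proved in \cite{openai1,openai2} for collars whose width is a power
$\beta<1$ of the size of $X$, and for separations that open linearly away from
finitely many points.

For $X=\Lambda$ the collar is empty, and the circuit acts on ancillas alone.
This gives our main result.

\begin{theorem}[Efficient Preparation]\label{thm:prep}
There is a constant $C$ such that, for every $H$ as above and every
$0<\varepsilon<1$, some circuit of size at most
\be
\exp\Big(C\big(\log^7L+\log(1/\varepsilon)\big)^{15}\Big)
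\ee
turns a product state into a state $\sigma$ on $\Lambda$ with
$\Vert\sigma-P\Vert_1\leq\varepsilon$.
\end{theorem}

We have made no effort to optimize the exponents. Note that the theorem
asserts the existence of a circuit and gives no efficient way to find it.

Apart from standard facts, the proofs rely on the following result from the
recent preprint \cite[Section 3, Lemma ``Conditional information of one
cell'']{openai2}, which is stated there for exactly our class of Hamiltonians.
With $S$ the von Neumann entropy in $\Omega$, let
$I(A:D|B)=S(AB)+S(BD)-S(B)-S(ABD)$.

\medskip\noindent{\bf Cell bound.} {\em There are constants $C_1,C_2\geq1$
such that the following holds. Tile the plane by an axis-parallel grid of
squares of side $r\geq1$. Let $A$ consist of the sites of $\Lambda$ in one
square, and $B$ of those in any union of other squares. Let
$D\subset\Lambda\setminus(A\cup B)$ be at distance at least $r$ from the
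closed square defining $A$. Then}
\be\label{cell}
I(A:D|B)\leq\kappa(r):=C_1(1+\log r)^{C_2}.
\ee

\section{Proofs}\label{sec:proofs}

\subsection{Conventions and tools}

Fix $n$ as in Theorem \ref{thm:regen}, and set
$$
\eta=e^{-n},\quad \ell=\lfloor n^{1/7}\rfloor,\quad r=n^7,\quad
a=15\ell,\quad M=\ell^5,\quad c=\kappa(r)M .
$$
By taking $C$ large we may assume that $\ell$ exceeds any given constant, that
$2^\ell\geq L+10$, and that
\be\label{csmall}
4\leq c\leq n/(100\,\ell).
\ee
Thus $e^{-c\ell}$ is much larger than $\eta$, and $L\leq\eta^{-1/100}$.

Partition $\mathbb{Z}^2$ into {\em cells} of $r\times r$ sites. Unless stated
otherwise, regions are unions of cells and lengths are counted in cells.
Regions may extend beyond $\Lambda$. We write $X^{+k}$ for the union of the
cells within distance $k$ of $X$, and $X^c$ for the complement of $X$.

If $\xi\in\H\otimes\A$, with $\A$ any auxiliary space, we say that $\xi$ is
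{\em dominated on $X$} if its reduced density matrix on $X$ is at most
$\rho_X$. This property is preserved by contractions that do not act on $X$.
It is equivalent to $\xi=T\Omega$ for a contraction
$T:\H_{X^c}\to\H_{X^c}\otimes\A$.

The fidelity is $\F(\sigma,\rho)=\Vert\sqrt\sigma\sqrt\rho\Vert_1$. By
Uhlmann's theorem, the fidelity of the reduced density matrices of two vectors
$\psi,\phi$ on a common tensor factor is the maximum of
$|\langle\phi,A\psi\rangle|$ over contractions $A$ between the remaining
factors. For a state $\rho$ we also have
$|\F(\sigma,\rho)-\F(\sigma',\rho)|\leq\Vert\sigma-\sigma'\Vert_1^{1/2}$.
See \cite{watrous2018} for these facts.

A contraction $A$ between two systems of spins has {\em cost} at most $m$ if
$A=\langle0|U|0\rangle$, where $U$ is a circuit with at most $m$ gates and $m$
spins, $|0\rangle$ initializes the spins that are not inputs, and $\langle0|$
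postselects the spins that are not outputs. A vector of norm at most $1$ is
regarded as a contraction with no inputs. Costs are subadditive under products
and tensor products, and $A^*$ has the same cost as $A$. Every contraction on
$k$ spins has cost $q^{O(k)}$. We call an operator {\em cheap} if its cost is
$\exp(O(n^{15}))$. In particular, every contraction on $O(M)$ cells is cheap.

We use singular value amplification \cite{gslw2019} in the following form. Let
$A=\sum_is_i|u_i\rangle\langle v_i|$ be a singular value decomposition of a
contraction of cost $m$, and let $0<\delta<1/2$. There is a real odd
polynomial $p$, with $|p|\leq1$ on $[-1,1]$ and $p\geq1-\eta^{10}$ on
$[\delta,1]$, such that
\be\label{qsvt}
A^\sharp=\sum_ip(s_i)|u_i\rangle\langle v_i|
\quad\mbox{has cost}\quad O(mn/\delta).
\ee

The cell bound enters only through the next lemma.

\begin{lemma}\label{lem:petz}
Let $S$ and $U$ be disjoint regions, where $S$ has at most $M$ cells, and let
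$B=U\cap S^{+1}$. There is a cheap isometry
$\Gamma:\H_B\to\H_B\otimes\H_S\otimes\E$, with $\E$ consisting of $O(Mr^2)$
spins, such that
$$
\F\big(\tr\nolimits_\E\Gamma\rho_U\Gamma^*,\rho_{U\cup S}\big)\geq e^{-c/2}.
$$
\end{lemma}

\noindent{\em Proof.\/}
Apply the chain rule, adding the cells of $S$ one at a time. By \eq{cell},
$I(S:U\setminus B\,|\,B)\leq c$. The theorem of Fawzi and Renner
\cite{fr2015} states that some channel from $B$ to $B\cup S$ maps $\rho_U$ to
a state whose fidelity with $\rho_{U\cup S}$ is at least
$\exp(-I(S:U\setminus B|B)/2)$. Let $\Gamma$ be a minimal Stinespring isometry
of this channel. \qed

\medskip
The next lemma says that, on a vector whose excitations are confined to a
region $B$, the ground state projection can be applied by acting near $B$. It
is proved in Section \ref{sec:lemmas}.

\begin{lemma}\label{lem:filter}
Let $B$ and $Q$ be regions. There is a convex combination
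$G=\sum_jp_jU_j'U_j''$ with $e^{O(n)}$ terms, of cost $e^{O(n^2)}$, where
$U_j'$ is a unitary supported in $B^{+1}\cap(Q^c)^{+1}$ and $U_j''$ is a
unitary supported in $B^{+1}\cap Q^{+1}$, with the following property. If
$\xi\in\H\otimes\A$ has norm at most $1$ and is dominated on every connected
set of sites in $\Lambda\setminus B$, then
\be\label{filter}
\Vert(G-P)\xi\Vert\leq\eta^{20}.
\ee
\end{lemma}

When $Q$ is not mentioned we take it to be empty and write $G_B$ for $G$.
Since $G$ is a contraction, \eq{filter} with $\xi=\Omega$ also gives
\be\label{adjoint}
\Vert G^*\Omega-\Omega\Vert\leq2\eta^{10}.
\ee

\subsection{Regenerators}

Let $X$ be a region and $X'$ a fresh copy of its spins. Write $\Omega'$ for
the ground state with $X'$ in the place of $X$. A {\em regenerator} for $X$
with collar $b$ is a contraction
$$
W:\H_{X^{+b}\setminus X}\to\H_{X^{+b}\setminus X}\otimes\H_{X'}\otimes\E,
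$$
with $\E$ some system of spins, such that for a unit vector
$\chi\in\H_X\otimes\E$,
\be\label{regen}
\Vert W\Omega-\Omega'\otimes\chi\Vert\leq\eta^8,\qquad
\Vert W^*(\Omega'\otimes\chi)-\Omega\Vert\leq\eta^8 .
\ee
Note that $W$ does not act on $X$.

Suppose that such a $W$ exists, and let $U$ be disjoint from $X^{+b}$. The
reduced density matrix of $W\Omega$ on $X\cup U$ is at most $\rho_{X\cup U}$
and has trace at least $1-2\eta^8$. It is also within $2\eta^8$ of
$\chi_X\otimes\rho_U$ in trace norm, where $\chi_X$ is the reduced density
matrix of $\chi$. Hence
\be\label{product}
\Vert\chi_X-\rho_X\Vert_1\leq4\eta^8,\qquad
\Vert\rho_{X\cup U}-\rho_X\otimes\rho_U\Vert_1\leq\eta^7 .
\ee

We first show that a procedure which regenerates with small amplitude can be
turned into a regenerator.

\begin{lemma}\label{lem:amp}
Let $Y=X^{+1}$ and $D=Y^{+b}\setminus Y$, with $b\geq1$. Let
$V:\H_D\to\H_D\otimes\H_{Y'}\otimes\E$ be a contraction of cost $m$, and
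suppose that
$$
f:=\Vert\langle\Omega'|V\Omega\Vert\geq e^{-c},
$$
where $\Omega'$ has $Y'$ in the place of $Y$. Then $X$ has a regenerator with
collar $b+2$ and cost $e^{O(n)}(m+e^{O(n^2)})$.
\end{lemma}

\noindent{\em Proof.\/}
Define the unit vector $\chi\in\H_Y\otimes\E$ by
$\langle\Omega'|V\Omega=f\chi$, and put $\phi=\Omega'\otimes\chi$. Let $G'$ be
the operator $G_{Y^{+b}}$, acting on the system in which $Y'$ replaces $Y$,
and set
$$
A=G'\,V\,G_D^* .
$$
Of the original spins, $A$ acts only on those in $X^{+(b+2)}\setminus X$.

The vector $V\Omega$ is dominated on the complement of $Y^{+b}$. By
\eq{adjoint} and \eq{filter},
\be\label{sv1}
\Vert A\Omega-f\phi\Vert\leq3\eta^{10}.
\ee
Next, $f\phi$ is obtained from $\Omega$ by a contraction that does not act on
$Y$, so it is dominated on $Y$. It is also dominated on the complement of
$Y^{+b}$. Both properties pass to $fV^*\phi$. A connected set of sites that
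avoids $D$ lies in one of these two regions. Therefore
$\Vert(G_D-P)V^*\phi\Vert\leq\eta^{20}/f$. Since $PV^*\phi=f\Omega$, another
use of \eq{adjoint} gives
\be\label{sv2}
\Vert A^*\phi-f\Omega\Vert\leq3\eta^{10}.
\ee

Let $\hat A$ be the self-adjoint block matrix with off-diagonal entries $A$
and $A^*$, and let $u=\Omega\oplus\phi$. By \eq{sv1} and \eq{sv2},
$\Vert(\hat A-f)u\Vert\leq5\eta^{10}$. Hence the component of $u$ in the
spectral subspace $\hat A<f/2$ has norm at most $10\eta^{10}/f$. Apply
\eq{qsvt} with $\delta=e^{-c}/2$. Then
$$
\Vert p(\hat A)u-u\Vert\leq2\eta^{10}+20\eta^{10}/f\leq\eta^8 .
$$
As $p$ is odd, the entries of $p(\hat A)$ are $A^\sharp$ and its adjoint. So
$W=A^\sharp$ satisfies \eq{regen}, once we count the old spins of
$Y\setminus X$ as part of $\E$ and let their new copies take their place. \qed

\medskip
The accuracy of $W$ does not depend on that of $V$. For this reason no errors
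accumulate in the following recursion.

Call a rectangle of $u\times v$ cells {\em admissible} if
$(u+10)(v+10)\leq4^\ell$, and {\em thin} if in addition
$\min(u,v)\leq\ell^3$. Let $X$ be admissible, with $u\geq v$, and let
$Y=X^{+1}$. If $Y$ has at most $M$ cells, we stop. Otherwise we write
\be\label{split}
Y=Y_1\cup S\cup Y_2,
\ee
where $S$ is a band of $a\times(v+2)$ cells across the middle of $Y$, and we
repeat the procedure with $Y_1$ and with $Y_2$. In this case $u\geq\ell^2$,
and $Y_i$ has sides at most $u/2$ and $v+2$. Hence $(u+10)(v+10)$ decreases by
at least a factor $3/4$, and the resulting tree has depth at most $5\ell$.

A {\em bridge} for \eq{split} is a contraction
$\Gamma:\H_{Y^{+1}\setminus Y}\to
\H_{Y^{+1}\setminus Y}\otimes\H_{S'}\otimes\E$
such that the reduced density matrix of $\Gamma\Omega$ on $Y^c\cup S'$ has
fidelity at least $2e^{-c}$ with $\rho_{Y^c\cup S}$.

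\begin{proposition}\label{prop:rec}
If all the splittings in the tree of an admissible rectangle $X$ have cheap
bridges, then $X$ has a cheap regenerator with collar $a$. In particular, this
holds for every thin rectangle.
\end{proposition}

\noindent{\em Proof.\/}
We show by induction that a node of height $j$ has a regenerator with collar
$2j+3\leq a$. At a leaf, Lemma \ref{lem:petz} with $S=Y$ and $U=Y^c$ gives an
operator $V$ to which Lemma \ref{lem:amp} applies with $b=1$.

At any other node, let $W_1,W_2$ be regenerators for $Y_1,Y_2$ with collar
$b=2j+1$, and let $\Gamma$ be a bridge. Set $V=W_2W_1\Gamma$, where the $W_i$
use the new spins $S'$ in the place of $S$. Since $S$ has width $a$, neither
$W_i$ acts on $Y_1\cup Y_2$. Thus, of the original spins, $V$ acts only on
$Y^{+b}\setminus Y$.

By Uhlmann's theorem, there is a contraction $A$ from $\H_Y$ and the
environment of $\Gamma$ to $\H_{Y_1\cup Y_2}$ such that
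$|\langle\Omega,A\Gamma\Omega\rangle|\geq2e^{-c}$. Here the first $\Omega$ has
$S'$ in the place of $S$. The operator $A$ commutes with $W_1$ and $W_2$. By
\eq{regen}, $W_1^*W_2^*(\Omega'\otimes\chi_1\otimes\chi_2)$ is within
$2\eta^8$ of $\Omega$. Hence
$$
\Vert\langle\Omega'|V\Omega\Vert\geq
|\langle\Omega'\otimes\chi_1\otimes\chi_2,AV\Omega\rangle|
\geq2e^{-c}-2\eta^8\geq e^{-c},
$$
and Lemma \ref{lem:amp} completes the induction.

At each level the cost is increased by a cheap amount and multiplied by
$e^{O(n)}$. The total factor is $e^{O(n\ell)}$, so the result is cheap.

If $X$ is thin, every band in its tree has at most
$a(\ell^3+10\ell+2)\leq M$ cells. Lemma \ref{lem:petz} with $U=Y^c$ then
provides the bridges. \qed

\subsection{Preparation of a strip}

For a general rectangle the band $S$ is long, and Lemma \ref{lem:petz} does
not apply. We will prepare most of $S$ separately.

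\begin{proposition}\label{prop:strip}
Let $X$ be a rectangle with sides at most $2a+1$ and $2^\ell$. There is a
cheap vector $\theta$, on a copy of $X$ and ancillas, whose reduced density
matrix satisfies $\Vert\theta_X-\rho_X\Vert_1\leq5\eta$.
\end{proposition}

The vector $\chi$ in \eq{regen} has the desired reduced density matrix. The
problem is to make it without a copy of $\Omega$ for $W$ to act on. To run an
induction, we must also prepare the vectors that replace $\chi$ when the
ground state is disturbed near the ends of the strip.

\vspace{.3cm}\noindent{\em The induction hypothesis}:
Choose cell coordinates along the strip, and set
$$
h_k=a+k(a+3),\qquad e_k=ka,\qquad w=4a\ell .
$$
Then $h_k+2a\leq w$ for $0\leq k\leq\ell$. A strip of generation $k$ is a
rectangle $X=[x_1,x_2]\times[-h_k,h_k]$ of length at most $a+1+2^{\ell-k}$. We
may assume that the rectangle in the proposition is a strip of generation $0$.
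With a strip $X$ we associate
$$
Z=X^{+a},\qquad R=[x_1+e_k,x_2-e_k]\times[-w,w].
$$
The rectangle $R$ may be empty. All the rectangles to which we apply
Proposition \ref{prop:rec} or \eq{product} in this subsection have length at
most $2^{\ell+1}$ and height at most $2w+5\leq\ell^3$, so they are thin.

Fix a cheap regenerator $W$ for $X$ with collar $a$, and put
$\O=\H_X\otimes\E$. Following $W$ by the exchange of $X$ and $X'$ gives a
cheap contraction $\hat W:\H\to\H\otimes\O$, supported in $Z$. Define
$$
K=\langle\Omega|\hat W:\H\to\O .
$$
By \eq{regen},
\be\label{K}
\Vert K\Omega-\chi\Vert\leq\eta^8,\qquad
\Vert K^*\chi-\Omega\Vert\leq\eta^8 .
\ee
Since $W$ does not act on $X$, we have $KO=OK$ for every operator $O$ on $X$.
On the right side, $O$ acts on the factor $\H_X$ of $\O$.

The following lemma is proved in Section \ref{sec:lemmas}.

\begin{lemma}\label{lem:dim}
There is a projection $\Pi$ on $\O$, of rank at most $d_0=\exp(O(n^{15}))$,
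such that $\Vert(1-\Pi)K\xi\Vert\leq2\eta^3$ for every $\A$ and every
$\xi\in\H\otimes\A$ that is dominated on $R$.
\end{lemma}

For each strip $X$ we will construct a contraction
$J:\mathbb{C}^{d_0}\to\O$ such that
\be\label{IH}
\Vert(1-JJ^*)K\xi\Vert\leq\varepsilon_k
\quad\mbox{for all $\xi\in\H\otimes\A$ dominated on $R$.}
\ee
The construction proceeds from generation $\ell$ to generation $0$. We first
find a contraction $E$, from a space of dimension $\exp(O(n^{15}))$ to $\O$,
such that for every $\xi$ as in \eq{IH} there is a vector $x$ with
\be\label{E}
\Vert x\Vert\leq e^c,\qquad
\Vert K\xi-Ex\Vert\leq e^c(4\varepsilon_{k+1}+5\eta^8).
\ee
Here $x$ lies in the tensor product of the domain of $E$ with $\A$, and
$\varepsilon_{\ell+1}=0$. We then derive \eq{IH} from \eq{E}.

\vspace{.3cm}\noindent{\em Short strips}:
Suppose that $X$ has length at most $10a$, as is always the case in generation
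$\ell$. Then $Z$ has at most $M$ cells. Let $\Phi$ be a purification of
$\rho_Z$ on two copies of $\H_Z$. We have $\Omega=\iota\Phi$ for a contraction
$\iota$ from the second copy to $\H_{Z^c}$. The operator
$E=\langle\Phi|\hat W$ is cheap, and $K\xi=E\iota^*\xi$. This proves \eq{E}.

\vspace{.3cm}\noindent{\em Gluing two halves}:
Suppose that $X$ is longer than $10a$, and write $h=h_k$. Define
\begin{eqnarray*}
X_1&=&[x_1-a,\,m]\times[-h_{k+1},h_{k+1}],\\
X_2&=&[m+a+1,\,x_2+a]\times[-h_{k+1},h_{k+1}],
\end{eqnarray*}
with $m$ chosen so that their lengths differ by at most one. These are strips
of generation $k+1$. Let $R_i,K_i,\chi_i,J_i$ be the objects associated with
$X_i$. Note that $R_i\subset R$. We also need two wide rectangles and a neck
joining them:
\begin{eqnarray*}
\Sigma_1&=&[x_1-a-3,\,m]\times[-w-2,w+2],\\
\Sigma_2&=&[m+a+1,\,x_2+a+3]\times[-w-2,w+2],\\
N&=&[m+1,\,m+a]\times[-h-a-2,h+a+2].
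\end{eqnarray*}
Put $\Sigma=\Sigma_1\cup N\cup\Sigma_2$ and $B=\Sigma^c\cup N^{+1}$. The neck
has at most $M$ cells. From the definitions one checks that
\be\label{geom}
Z^{+2}\subset\Sigma,\qquad B^{+1}\cap Z^{+2}\subset N^{+2},\qquad
R_i\cap B^{+1}=\emptyset,
\ee
and that $Z$, $N^{+1}\cap\Sigma$ and $N^{+2}\cap Z^{+2}$ are contained in
$X_1\cup N\cup X_2$.

Take two independent copies of the ground state, $\Omega\otimes\Omega$. Use
the spins $\Sigma_1$ of the first copy and the spins $\Sigma_2$ of the second.
Their joint state is $\rho_{\Sigma_1}\otimes\rho_{\Sigma_2}$, which by
\eq{product} is within $\eta^7$ of $\rho_{\Sigma_1\cup\Sigma_2}$. Apply to
them the isometry $\Gamma$ of Lemma \ref{lem:petz}, with $S=N$ and
$U=\Sigma_1\cup\Sigma_2$. The resulting state on $\Sigma$ has fidelity at
least $e^{-c/2}-\eta^3\geq e^{-c}$ with $\rho_\Sigma$. Hence there is a
contraction $A$, from all the spins not used in $\Sigma$ to $\H_{\Sigma^c}$,
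such that
$$
\psi=A\Gamma(\Omega\otimes\Omega)\in\H
\qquad\mbox{satisfies}\qquad P\psi=f\Omega,\quad f\geq e^{-c}.
$$
We have no control over the cost of $A$, and we will not need to implement it.

The vector $\psi$ is dominated on each $\Sigma_i\setminus N^{+1}$. So Lemma
\ref{lem:filter} applies to it, with the above $B$ and with $Q=Z^{+1}$, and
gives
\be\label{bra}
\Big\Vert\Omega-\frac1f\sum_jp_jU_j'U_j''\psi\Big\Vert\leq e^c\eta^{20}.
\ee
By \eq{geom}, $U_j''$ is supported in $N^{+2}\cap Z^{+2}\subset\Sigma$, while
$U_j'$ acts neither on $Z$ nor on $R_1\cup R_2$.

Now let $\xi$ be dominated on $R$, and insert \eq{bra} for the bra in
$K\xi=\langle\Omega|\hat W\xi$. The operator $\hat W$ commutes with
$U_j'^{\,*}$, and both $\hat W$ and $U_j''^{\,*}$ commute with $A^*$. Up to an
error $e^c\eta^{20}$ we therefore have
\be\label{rep}
K\xi\approx\frac1f\sum_jp_j\langle\Omega\otimes\Omega|\,O_j\,\xi_j,
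\qquad O_j=\Gamma^*U_j''^{\,*}\hat W,\quad \xi_j=A^*U_j'^{\,*}\xi .
\ee
The vector $\xi_j$ lives on the two copies of the system, the neck, the
environment of $\Gamma$, and $\A$. It is dominated on $R_1$ in the first copy
and on $R_2$ in the second. Of the spins in the two copies, $O_j$ acts only on
$X_1$ in the first and $X_2$ in the second. It thus commutes with
$K_1\otimes K_2$.

We make three replacements in each term of \eq{rep}. First, by \eq{K}, with an
error of at most $2\eta^8$,
$$
\langle\Omega\otimes\Omega|\,O_j\,\xi_j\approx
\langle\chi_1\otimes\chi_2|\,O_j\,(K_1\otimes K_2)\xi_j .
$$
Second, we replace $\chi_i$ by $\theta_i=J_iJ_i^*\chi_i$. By \eq{K} and
\eq{IH} with $\xi=\Omega$, the two replacements cost at most
$2(\varepsilon_{k+1}+\eta^8)$. Third, we insert $J_1J_1^*\otimes J_2J_2^*$ to
the left of $K_1\otimes K_2$. Since $K_2\xi_j$ is dominated on $R_1$, and
$K_1\xi_j$ on $R_2$, the error is at most $2\varepsilon_{k+1}$ by \eq{IH}.

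Introduce a register with basis $|j\rangle$, and define
\begin{eqnarray*}
\Theta&=&\sum_j\sqrt{p_j}\,\langle j|\otimes\Gamma^*U_j''^{\,*},\\
E&=&\langle\theta_1\otimes\theta_2|\;\Theta\,\hat W\,(J_1\otimes J_2),\\
x&=&\frac1f\sum_j\sqrt{p_j}\,|j\rangle\otimes
(J_1^*K_1\otimes J_2^*K_2)\,\xi_j .
\end{eqnarray*}
The operator $\Theta$ is a contraction on $O(Mr^2)$ spins, so it is cheap. The
contraction $E$ does not depend on $\xi$. Its domain consists of two copies of
$\mathbb{C}^{d_0}$, the neck, the environment of $\Gamma$, and the register
$j$. Adding the errors above proves \eq{E}.

Observe that $E$ involves no copy of $\Omega$. The vector $\theta_i$ is $J_i$
applied to a vector in $\mathbb{C}^{d_0}$. Hence the cost of $E$ is at most
twice the sum of the costs of $J_1$ and $J_2$, plus a cheap amount.

\vspace{.3cm}\noindent{\em Reducing the dimension}:
Write $E=\sum_is_i|u_i\rangle\langle v_i|$, and let $\Pi_E$ be the projection
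onto the span of the $u_i$ with $s_i\geq\eta^2$. Let $\mathcal{K}$ be the
image under $\Pi_E$ of the range of the projection $\Pi$ of Lemma
\ref{lem:dim}. Then $\dim\mathcal{K}\leq d_0$. For $\xi$ dominated on $R$,
\begin{eqnarray*}
\Vert K\xi-\Pi_E\Pi K\xi\Vert
&\leq&\Vert(1-\Pi_E)K\xi\Vert+\Vert(1-\Pi)K\xi\Vert\\
&\leq&e^c(4\varepsilon_{k+1}+5\eta^8)+e^c\eta^2+2\eta^3 .
\end{eqnarray*}
The map $v_i\mapsto u_i$, restricted to $s_i\geq\eta^2$, is an isometry whose
range contains $\mathcal{K}$. Let $\iota$ be a partial isometry from
$\mathbb{C}^{d_0}$ onto the preimage of $\mathcal{K}$. It acts between spaces
of dimension $\exp(O(n^{15}))$, so it is cheap. Set $J=E^\sharp\iota$, using
\eq{qsvt} with $\delta=\eta^2$. Then $J$ is within $\eta^{10}$ of a partial
isometry onto $\mathcal{K}$, and $JJ^*$ is within $2\eta^{10}$ of the
projection onto $\mathcal{K}$. Thus \eq{IH} holds with
\be\label{err}
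\varepsilon_k=4e^c\varepsilon_{k+1}+2e^c\eta^2 .
\ee
It is essential that the large factor $1/\delta$ enters the cost of $J$ but
not the error \eq{err}.

\vspace{.3cm}
By \eq{err} and \eq{csmall},
$\varepsilon_0\leq(4e^c)^{\ell+1}\eta^2\leq\eta$. In each generation the cost
is increased by a cheap amount and multiplied by $e^{O(n)}$, so the operator
$J$ of generation $0$ is cheap. The vector $\theta=JJ^*\chi$ is then cheap and
is within $2\eta$ of $\chi$. Together with \eq{product}, this proves
Proposition \ref{prop:strip}. \qed

\subsection{General rectangles. Proof of Theorems \ref{thm:regen} and
\ref{thm:prep}}

We show that every splitting \eq{split} has a cheap bridge. If $S$ has at most
$M$ cells, Lemma \ref{lem:petz} gives one. Otherwise, let $S_0$ be the band
$S$ with a square of $a\times a$ cells removed from each end. Then $S_0$ is
thin, its length is at most $2^\ell$, and $S_0^{+a}\subset Y$.

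Prepare the vector $\theta$ of Proposition \ref{prop:strip} on a fresh copy of
$S_0$. The state of this copy and of $Y^c$ is $\theta_{S_0}\otimes\rho_{Y^c}$.
By \eq{product}, it is within $6\eta$ of $\rho_{S_0\cup Y^c}$. Now add the two
squares, using Lemma \ref{lem:petz} with $S\setminus S_0$ in the role of $S$
and with $U=S_0\cup Y^c$. Of the original spins, this acts only on
$Y^{+1}\setminus Y$. The resulting fidelity is at least
$$
e^{-c/2}-\sqrt{6\eta}\geq2e^{-c}.
$$
So we have a cheap bridge. By Proposition \ref{prop:rec}, every admissible
rectangle has a cheap regenerator with collar $a$.

Let $X\subset\Lambda$ be a rectangle of sites, and $\bar X$ the smallest
rectangle of cells containing it. Then $\bar X$ is admissible, and all sites
of $\bar X^{+a}$ are within distance $(a+1)r\leq n^8$ of $X$. The bound
\eq{cluster} follows from \eq{product}.

To define $\mathcal{R}$, discard $\bar X\setminus X$, run the circuit of the
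regenerator for $\bar X$ without postselection, and keep only the new system.
By \eq{regen}, the output $\sigma$ satisfies
$\langle\Omega,\sigma\Omega\rangle\geq1-2\eta^8$. Hence
$\Vert\sigma-P\Vert_1\leq2\sqrt2\,\eta^4\leq\eta$. This proves Theorem
\ref{thm:regen}.

Theorem \ref{thm:prep} is the case $X=\Lambda$, with
$n=\lceil C\log^7L+\log(1/\varepsilon)\rceil$. \qed

\subsection{Proof of the two remaining lemmas}\label{sec:lemmas}

\noindent{\em Proof of Lemma \ref{lem:filter}.\/}
In this proof distances are counted in sites. We need the Lieb-Robinson bound
in a form that does not involve the dimension of the spins
\cite{hk2006,hastings2010}. If an interaction $\Phi$ satisfies
$\sum_{Z\ni x}|Z|\,\Vert\Phi(Z)\Vert e^{\lambda\,{\rm diam}Z}\leq s$ for all
$x$, and $A,A'$ have disjoint supports $X,X'$, then its dynamics obeys
\be\label{lr}
\Vert[\tau_t(A),A']\Vert\leq
2\Vert A\Vert\,\Vert A'\Vert\,|X|\,e^{2s|t|-\lambda d(X,X')} .
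\ee

Write $H=\sum_xh_x$, where $h_x$ is supported within distance $1$ of $x$,
$\Vert h_x\Vert\leq6$, and $\langle\Omega,h_x\Omega\rangle=0$. Let $g$ be the
centered Gaussian density of variance $80n/\gamma^2$. Its Fourier transform is
at most $\eta^{40}$ on $[\gamma,\infty)$, and its mass outside $[-t_0,t_0]$ is
at most $\eta^{40}$ for some $t_0=O(n)$.

The operators $\tilde h_x=\int g(t)e^{itH}h_xe^{-itH}dt$ sum to $H$, and
$\Vert\tilde h_x\Omega\Vert\leq6\eta^{40}$ by \eq{gap}. Define $k_x$ in the
same way, but using only the terms of $H$ inside the square $b_x$ of radius
$r_0$ around $x$. By \eq{lr} and Duhamel's formula, we can choose $r_0$ to be
a constant multiple of $n$ so that $\Vert k_x-\tilde h_x\Vert\leq\eta^{35}$.
With $H'_\S=\sum_{x\in\S}k_x$, we obtain
\be\label{kx}
\Vert k_x\Vert\leq6,\qquad\Vert k_x\Omega\Vert\leq2\eta^{35},\qquad
\Vert H'_\Lambda-H\Vert\leq\eta^{34}.
\ee

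We also have $\Vert\int g(t)e^{itH}dt-P\Vert\leq\eta^{40}$. A Riemann sum with
$e^{O(n)}$ terms gives probabilities $p_j$ and times $|t_j|\leq t_0$ such that
$\Vert\sum_jp_je^{it_jH}-P\Vert\leq\eta^{35}$.

Let $\S$ be the set of $x\in\Lambda$ for which $b_x\cap\Lambda$ is disjoint
from $B$. For such $x$, domination gives
$\Vert k_x\xi\Vert\leq\Vert k_x\Omega\Vert$. By \eq{kx},
$\Vert e^{-itH'_\S}\xi-\xi\Vert\leq\eta^{33}$ for $|t|\leq t_0$. Setting
$\S'=\S\cup(Q\cap\Lambda)$, we conclude that
\be\label{twofactors}
\Big\Vert P\xi-\sum_jp_j
\big(e^{it_jH'_\Lambda}e^{-it_jH'_{\S'}}\big)
\big(e^{it_jH'_{\S'}}e^{-it_jH'_\S}\big)\xi\Big\Vert\leq\eta^{32}.
\ee

It remains to localize the two factors. Let $\S_1\subset\S_2\subset\Lambda$,
and let $\mathcal{N}$ be the set of sites within distance $r/2$ of
$\S_2\setminus\S_1$. The unitaries
$$
e^{itH'_{\S_2}}e^{-itH'_{\S_1}}\qquad\mbox{and}\qquad
e^{itH'_{\S_2\cap\mathcal{N}}}e^{-itH'_{\S_1\cap\mathcal{N}}}
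$$
both solve $\dot U=i\tau_t(H'_{\S_2\setminus\S_1})U$, where $\tau$ is
generated by $H'_{\S_2}$ for the first and by $H'_{\S_2\cap\mathcal{N}}$ for
the second. For $|t|\leq t_0$, Duhamel's formula bounds their difference by
$t_0^2L^4$ times the largest value of $\Vert[k_y,\tau_{t'}(k_x)]\Vert$, where
$x\in\S_2\setminus\S_1$, $y\notin\mathcal{N}$, $|t'|\leq t_0$, and $\tau$ is
the second dynamics. We apply \eq{lr} with $\lambda=1/r_0$ and $s=O(n^4)$.
This bounds the commutator by $\exp(O(n^5)-r/(2r_0))$. Since $r=n^7$, the two
unitaries differ by at most $\eta^{35}$.

Now $\Lambda\setminus\S'$ lies in $Q^c$ and $\S'\setminus\S$ lies in $Q$, and
both sets are within distance $r_0$ of $B$. As $r/2+2r_0\leq r$, the localized
versions of the two factors in \eq{twofactors} have the required supports.

Finally, we replace each exponential by a Trotter product with $e^{O(n)}$
steps, at an additional error $\eta^{35}$. Each $k_x$ acts on $O(n^2)$ spins,
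so the resulting unitaries $U_j',U_j''$ have cost $e^{O(n^2)}$. The convex
combination is implemented by preparing $\sum_j\sqrt{p_j}|j\rangle$, applying
$U_j'U_j''$ controlled on $j$, and postselecting on the same vector. Its cost
is again $e^{O(n^2)}$. \qed

\medskip
\noindent{\em Proof of Lemma \ref{lem:dim}.\/}
Let $Z_0$ be the part of $Z$ in the columns $[x_1+e_k+a,\,x_2-e_k-a]$, and let
$Z_1=Z\setminus Z_0$ be the two ends. Then $Z_0^{+a}\subset R$, and $Z_1$ has
at most $M$ cells. Put $d=\dim\H_{Z_1}$ and $U=R^c\setminus Z_1$.

By \eq{product}, $\rho_{Z_0\cup U}$ is within $\eta^7$ of
$\rho_{Z_0}\otimes\rho_U$. By Uhlmann's theorem, the latter state has an
extension $\tilde\rho$ to $Z\cup U$ with
$\Vert\tilde\rho-\rho_{Z\cup U}\Vert_1\leq2\eta^{7/2}\leq\eta^3$. Averaging
$\tilde\rho$ over the $d^2$ Weyl operators of $Z_1$ shows that
\be\label{dom}
\tilde\rho\leq d\;1_{Z_1}\otimes\rho_{Z_0}\otimes\rho_U .
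\ee

Let $\varphi$ and $\varphi'$ be purifications of $\rho_{Z_0}$ and $\rho_U$,
and let $|\alpha\rangle$ run over an orthonormal basis of $\H_{Z_1}$. Put
$y_\alpha=\hat W(|\alpha\rangle\otimes\varphi)$, and let $\sigma_\alpha$ be
the reduced density matrix of $y_\alpha$ on $\O$. We define $\Pi$ as the
spectral projection of $\sum_\alpha\sigma_\alpha$ for the eigenvalues greater
than $\lambda=\eta^6/d^3$. Its rank is at most
$d/\lambda=d^4\eta^{-6}=\exp(O(n^{15}))$.

Let $\xi=T\Omega$ with $T$ a contraction acting on $R^c$, and let
$v\in\O\otimes\A$ be a unit vector with $\Pi v=0$. The operator
$O=\langle v|\hat WT$ is a contraction supported in $Z\cup U$, and
$\langle v,K\xi\rangle=\langle\Omega,O\Omega\rangle$. By the Cauchy-Schwarz
inequality and \eq{dom},
\be\label{cs}
|\langle v,K\xi\rangle|\leq\eta^3+
\Big(d\sum_\beta\big\Vert O(|\beta\rangle\otimes\varphi\otimes\varphi')
\big\Vert^2\Big)^{1/2}.
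\ee
Since $T$ does not act on $Z_0$, we can write
$T(|\beta\rangle\otimes\varphi')=\sum_\alpha|\alpha\rangle\otimes
t_{\alpha\beta}$ with $\sum_\alpha\Vert t_{\alpha\beta}\Vert^2\leq1$. Then
$$
O(|\beta\rangle\otimes\varphi\otimes\varphi')
=\sum_\alpha\langle v|\,(y_\alpha\otimes t_{\alpha\beta}) .
$$
Let $\sigma'_{\alpha\beta}\leq\Vert t_{\alpha\beta}\Vert^2$ be the reduced
density matrix of $t_{\alpha\beta}$ on $\A$. The squared norm of the term with
index $\alpha$ is
$$
\langle v,(\sigma_\alpha\otimes\sigma'_{\alpha\beta})v\rangle
\leq\lambda\Vert t_{\alpha\beta}\Vert^2 .
$$
Each summand in \eq{cs} is therefore at most $d\lambda$, and the right side of
\eq{cs} is at most $\eta^3+(d^3\lambda)^{1/2}=2\eta^3$. Taking the supremum
over $v$ proves the lemma. \qed

\section{Applications and Generalizations}\label{sec:appgen}

Theorem \ref{thm:prep} limits the computational hardness of gapped systems.
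Fix $q$ and $\gamma$, and suppose that a Hamiltonian of our class is promised
to have a unique ground state with gap at least $\gamma$. Consider the problem
of deciding whether its ground state energy is at most $E_1$ or at least
$E_2$, where $E_2-E_1$ is inverse polynomial in $L$. In the first case, a
classical description of the circuit of Theorem \ref{thm:prep} is a witness of
quasi-polynomial length. A quantum verifier runs the circuit polynomially many
times and estimates the energy. In the second case, no circuit passes this
test, by the variational principle. The problem therefore belongs to the
quasi-polynomial version of the class QCMA. In particular, it cannot be
QMA-hard unless every problem in QMA has classical witnesses that can be
checked in quasi-polynomial quantum time.

One should not expect the circuit to be easy to find. A classical tiling
problem with a unique solution defines a gapped Hamiltonian, and finding that
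solution is NP-hard under randomized reductions \cite{vv1986}. Whether the
quasi-polynomial bound can be improved to a polynomial one remains open.

We used the restriction to nearest-neighbor interactions only in order to
quote the cell bound. The rest of the argument applies to any finite-range
interaction on the square. It also needs much less than \eq{cell}: any bound
$\kappa(r)=r^{o(1)}$ gives \eq{csmall}, and hence both theorems.

The restriction to two dimensions is essential to the method. The boundary of
a strip meets the rest of the construction only at its two ends, and this
keeps $c$ small. In three dimensions the corresponding junctions are lines,
and our results do not extend to that case.

\end{document}
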